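# Uniqueness, nondegeneracy and Morse index of the excited states of the Schrödinger–Newton system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choquard, Stubbe and Vuffray proved that the radial Schrödinger–Newton system has exactly one positive bound state in every dimension $d$. We classify all radial bound states, including the sign-changing ones, in every integer dimension. For real $0<d\le5$ and each $n\ge0$ there is, up to sign and scaling, exactly one bound state with $n$ zeros. For $d\le4$ this also holds with arbitrary angular momentum. For $d\ge6$ there is no sign-changing bound state. For $d=3,4,5$ the $n$-th state is radially nondegenerate and has radial Morse index $n+1$. The proof reduces the fourth-order linearized system to a scalar Sturm–Liouville equation that is regular at the zeros of the solution.

## 1. Introduction

Let $d>0$ and $\ell\ge0$ be real. Put $\mu=r^{d-1}$ and $\Delta f=\mu^{-1}(\mu f')'$. We study

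$$
\Delta u-\frac{\ell(\ell+d-2)}{r^2}\,u+Wu=0,\qquad \Delta W=-u^2, \tag{1.1}
$$

$$
u=r^\ell w,\qquad w(0)=a>0,\quad W(0)=1,\quad w'(0)=W'(0)=0. \tag{1.2}
$$

For $\ell=0$ this is the system of [CSV], with $W=1-V$. The case $d=\ell=1$ describes odd states on the line, and $d=2$, $\ell\in\mathbb N$ describes planar vortex states [SV]. The condition $W(0)=1$ fixes the scaling

$$
(u,W)(r)\mapsto\lambda^2(u,W)(\lambda r). \tag{1.3}
$$

A *zero* always means a zero of $u$ with $r>0$. A solution is a *bound state* if it exists on $[0,\infty)$, has finitely many zeros, and $w(r)\to0$ as $r\to\infty$. It is *divergent* if $W<0$ and $ww'>0$ at some point. From such a point on, $|w|$ increases.

### Known results

*Positive solutions.* Lieb [Li] proved uniqueness of the ground state for $d=3$. The main theorem of [CSV] gives existence and uniqueness of the positive bound state for $\ell=0$ and all $d>0$, and shows that it has $a=1$ when $d\ge6$. For $d=3$, Ma and Zhao [MZ] removed the symmetry assumption, and Lenzmann [Le] and Wei and Winter [WW] proved nondegeneracy.

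The strongest results are due to Fan, Li and Zhang [FLZ] and to Xia, Zhang and Zhang [XZZ]. They prove uniqueness, nondegeneracy and Morse index one for positive solutions of $-\Delta U+U=(I_\alpha*U^p)U^{p-1}$. The first paper covers all admissible $p\ge2$. The second includes all admissible $p$ when $\alpha=2$.

*Excited states.* For $d=3$, Lions [Lo] found infinitely many radial solutions, and Tod and Moroz [TM] obtained bound states with any number of zeros. Stubbe and Vuffray [SV] did the same for $d=1,2$ and $\ell\ge0$, proving uniqueness only for $n=0$.

For the *local* equation $\Delta u-u+|u|^{p-1}u=0$, uniqueness of the radial state with $n$ zeros is a recent theorem of Tang [Ta]. It has since been extended to other local nonlinearities; see for example [GJL]. These results do not apply to (1.1).

For the Schrödinger–Newton system, uniqueness of excited states is the topic of Hingtgen's dissertation [Hi]. I have not had access to its full text and cannot compare with it in detail. I know of no published proof in any dimension.

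### New results

Our hypothesis is

$$
0<d\le4\ \text{ and }\ \ell\ge0,\qquad\text{or}\qquad 4<d\le5\ \text{ and }\ \ell=0. \tag{H}
$$

**Theorem A.** *Assume* (H). *There are numbers $a_0>a_1>a_2>\dots>0$ such that, with $a_{-1}=\infty$ and $a_\infty=\lim a_n\ge0$, the solution of* (1.1)–(1.2) *behaves as follows.*

1. *For $a=a_n$ it is an exponentially decaying bound state with exactly $n$ zeros.*
2. *For $a_n<a<a_{n-1}$ it is divergent and has exactly $n$ zeros.*
3. *For $0<a\le a_\infty$ it has infinitely many zeros.*

*In particular, for each $n\ge0$ there is exactly one bound state with $n$ zeros.*

Let $I_2$ denote the Newton kernel, so that $I_2*f=(-\Delta)^{-1}f$.

**Theorem B.** *Let $d\in\{3,4,5\}$. The nonzero real radial $H^1(\mathbb R^d)$ solutions of*

$$
-\Delta U+U=(I_2*U^2)\,U \tag{1.4}
$$

*are exactly $\pm U_0,\pm U_1,\dots$, where $U_n$ has $n$ zeros. On radial functions, the linearized operator*

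$$
L\xi=-\Delta\xi+\xi-(I_2*U_n^2)\,\xi-2U_n\,I_2*(U_n\xi)
$$

*has trivial kernel and exactly $n+1$ negative eigenvalues, counted with multiplicity.*

**Theorem C.** *Let $d\ge6$ and $\ell=0$. For $0<a<1$ the solution has infinitely many zeros. Consequently the positive solution $a=1$ is the only bound state.*

The contributions are the uniqueness, nondegeneracy and index statements for all $n\ge1$, the complete shooting diagram, and Theorem C. For $\ell=0$ every integer dimension is covered. I do not prove uniqueness for the non-integer values $5<d<6$, and Theorem B concerns radial perturbations only.

Comparing the derivative in the shooting parameter with the scaling mode is a classical idea for scalar equations; see [Kw]. The logarithmic variables, the function $W-u$ and the no-crossing argument used below come from [CSV]. The main new ingredient is identity (3.2).

## 2. Preliminaries

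With $D=d+2\ell$, the system reads

$$
(r^{D-1}w')'=-r^{D-1}Ww,\qquad \mu W'=-M,\qquad M(r):=\int_0^r\mu u^2 .
$$

The associated Volterra equations give a unique maximal solution. On compact intervals it depends smoothly on $(w(0),W(0))$. It can be continued as long as either $w$ or $W$ stays bounded. Zeros are simple, and $W$ is strictly decreasing. The letters $c,C$ denote positive constants.

The linearization of (1.1) is

$$
\Delta\varphi-\frac{\ell(\ell+d-2)}{r^2}\,\varphi+W\varphi=-u\psi,\qquad \Delta\psi=-2u\varphi. \tag{2.1}
$$

By (1.3), one solution is $(\alpha,\beta)=(2u+ru',\,2W+rW')$. Since $\beta=2W-r^{2-d}M$,

$$
-\mu\beta'=(4-d)M+rM'. \tag{2.2}
$$

Define the Pohozaev function

$$
P=\mu(u'\alpha-u\alpha')=r^{d-2}\Big[r^2u'^2+(d-2)ruu'+\big(r^2W-\ell(\ell+d-2)\big)u^2\Big]. \tag{2.3}
$$

Then $P(0)=0$, and

$$
P'=M'\beta,\qquad P=M\beta+\frac12r^{2-d}M^2+\frac{6-d}{2}\int_0^r\frac{M^2}{\mu}. \tag{2.4}
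$$

The first identity follows from (1.1) and (2.1). To check the second, differentiate it and use (2.2).

We also use $t=\log r$, with a dot for $d/dt$, and put

$$
k=d-2,\qquad \delta=d-4,\qquad \varepsilon=6-d,
$$

$$
y=r^2W,\quad z=-r^3W'=r^{4-d}M,\quad \rho=r^4u^2,\quad \Pi=r^\varepsilon P,\quad J=r^\varepsilon\int_0^r\frac{M^2}{\mu}.
$$

Then

$$
\dot y=2y-z,\qquad \dot z=\rho-\delta z,\qquad \dot J=\varepsilon J+z^2,\qquad \Pi=2yz-\tfrac12z^2+\tfrac\varepsilon2J. \tag{2.5}
$$

The function $v=r^{k/2}u$ satisfies

$$
\ddot v+\big(y-(\ell+k/2)^2\big)v=0. \tag{2.6}
$$

Finally, $N=kW+rW'=r^{-2}(ky-z)$ is strictly decreasing, because $N'=-ru^2$.

**Lemma 1.** *Let $0<d<6$. Exactly one of the following holds.*

- (O) *$W>0$ on $[0,\infty)$, and there are infinitely many zeros.*
- (D) *The solution is divergent.*
- (B) *The solution is a bound state. In this case $u$ and $u'$ decay exponentially, and for large $r$*

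$$
-Cr^2\le W\le-c,\qquad c\le-M''/M'\le Cr. \tag{2.7}
$$

*Proof.* Suppose first that $W$ becomes negative and the solution is not divergent. From some point on, $W\le-c^2$ and $r^{D-1}ww'$ is nonpositive and strictly increasing. Hence $ww'<0$ there, and the solution is global. The function $\vartheta=-w'/w>0$ satisfies

$$
\vartheta'=\vartheta^2-\frac{D-1}{r}\vartheta+W .
$$

If $\vartheta\le c/2$ at a large $r$, then $\vartheta'\le-c^2/2$ from there on, which contradicts $\vartheta>0$. So $\vartheta>c/2$ for large $r$. Thus $w$ decays exponentially, $M$ is bounded, and $|W|\le Cr^2$.

For large $C_1$ and large $r$, we have $\vartheta'\ge\vartheta^2/2$ in the region $\vartheta\ge C_1r$. This region is therefore forward invariant, and entering it would force blow-up. Hence $\vartheta\le C_1r$. Since $-M''/M'=2\vartheta-(D-1)/r$, we obtain (B).

Now suppose $W$ never becomes negative. Then $0<W\le1$ and the solution is global. Since $W'\le-cr^{1-d}$ for $r\ge1$, we must have $k>0$. As $(r^kW)'=r^{k-1}N$ and $N$ decreases, $N>0$ everywhere. Thus $0<z<ky$ and $|\dot y|\le(k+2)y$.

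Assume there are only finitely many zeros. If $y$ were unbounded, it would be arbitrarily large on distant $t$-intervals of length one, and (2.6) would give infinitely many zeros. So $y$ and $z$ are bounded, and the integrals of $\rho=\dot z+\delta z$ over unit intervals are bounded.

The function $x=r^2u$ has $x^2=\rho$ and solves a linear second-order equation in $t$ with bounded coefficients. Hence $x$ and $\dot x$ are bounded, and by (2.3) so is $\Pi$. This contradicts (2.5), because $\varepsilon>0$ and $J\to\infty$. So (O) holds. ∎

**Lemma 2.** *For a bound state with $0<d<6$, we have $P>0$ on $(0,\infty)$.*

*Proof.* We have $P(0)=P(\infty)=0$, with $\beta>0$ near $0$ and $\beta<0$ near $\infty$. By (2.4), $P>0$ for small and for large $r$.

If the claim failed, $P$ would have a nonpositive interior minimum. At that point $u\ne0$, since $P=r^du'^2>0$ at zeros. Hence $\beta=0$ there. The second identity in (2.4) then gives $P>0$, a contradiction. ∎

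## 3. Reduction to a scalar equation

Fix a bound state with $d<6$. Let $(\varphi,\psi)=\partial_a(u,W)$, which solves (2.1). Define

$$
Q=\mu(u'\varphi-u\varphi'),\qquad m=\partial_aM=-\mu\psi',\qquad A=Q\beta-P\psi.
$$

As in (2.4), $Q(0)=0$ and $Q'=M'\psi$. Therefore

$$
A'=Q\beta'-P\psi'. \tag{3.1}
$$

**Lemma 3.** *We have $A>0$ and $A'>0$ for small $r>0$. On all of $(0,\infty)$,*

$$
\boxed{\ \Big(\frac{\mu A'}{P^2}\Big)'=-\frac{2M'\mu\beta'}{P^3}\,A=\frac{2M'\big[(4-d)M+rM'\big]}{P^3}\,A\ } \tag{3.2}
$$

*Proof.* As $r\to0$,

$$
P\sim\frac{2a^2r^D}{D},\qquad m\sim\frac{2ar^D}{D},\qquad \mu\beta'=O(r^D).
$$

Also $Q=o(r^D)$, because $\psi(0)=0$. So $A(0)=0$ and $\mu A'\sim4a^3r^{2D}/D^2$. This proves the first claim.

By (2.1), the function $2\mu(\alpha'\varphi-\alpha\varphi')+\mu(\beta'\psi-\beta\psi')$ has zero derivative. It vanishes at the origin, hence identically. Writing $\Omega=\mu(\beta'\psi-\beta\psi')$, we obtain

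$$
Q\alpha-P\varphi=\mu u(\alpha'\varphi-\alpha\varphi')=-\tfrac12u\Omega .
$$

Multiply (3.1) by $\mu$ and differentiate, using $\Delta\beta=-2u\alpha$ and $\Delta\psi=-2u\varphi$:

$$
(\mu A')'=M'\Omega-2\mu u(Q\alpha-P\varphi)=2M'\Omega .
$$

The definition of $A$ and (3.1) also give $\mu(\beta A'-\beta'A)=P\Omega$. Hence

$$
P(\mu A')'=2M'\mu(\beta A'-\beta'A).
$$

Since $M'\beta=P'$, this is the first equality in (3.2). The second follows from (2.2). ∎

By Lemma 2, the coefficients of (3.2) are regular at the zeros of $u$. They also do not depend on the sign of $u$.

**Proposition 4.** *Assume* (H). *For every bound state, $A>0$ on $(0,\infty)$, and $A\ge cr^{-3}$ for large $r$.*

*Proof for $d\le4$.* The coefficient of $A$ on the right of (3.2) is nonnegative. So $\mu A'/P^2$ is nondecreasing as long as $A>0$. By Lemma 3, $A$ is positive and increasing on $(0,\infty)$. ∎

A reader interested only in $d\le4$ may skip to Section 5.

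## 4. Proof of Proposition 4 for $4<d\le5$

In this section $\ell=0$. By (2.5), for any constant $\sigma$,

$$
\frac{d}{dt}(z-\sigma y)=\rho-\sigma(k-\sigma)y\qquad\text{at points where } z=\sigma y. \tag{4.1}
$$

The following criterion applies to arbitrary solutions. It will be used again in Section 7.

**Lemma 5.** *Let $d>4$, $\ell=0$ and $\sigma_0=\min(\delta,2)$. Suppose that at some time $t_*$*

$$
y\ge k^2/2,\qquad z<\sigma_0y,\qquad \Pi<\delta y^2 .
$$

*Then $u$ has infinitely many zeros.*

*Proof.* Consider the maximal interval starting at $t_*$ on which $z<\sigma_0y$. There $\dot y>(2-\sigma_0)y\ge0$. Since $2-\sigma_0\ge\varepsilon$, we get $y\ge y(t_*)e^{\varepsilon(t-t_*)}$.

By (2.3) and (2.4),

$$
P=\dot v^2+(y-k^2/4)v^2,\qquad \dot P=\dot y\,v^2 .
$$

So $\Lambda=P/(y-k^2/4)$ satisfies $v^2\le\Lambda$ and

$$
\dot\Lambda=\frac{\dot y\,(v^2-\Lambda)}{y-k^2/4}\le0 .
$$

It follows that

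$$
\frac\rho y=\frac{r^\varepsilon v^2}{y}\le\frac{\Pi}{y(y-k^2/4)}\bigg|_{t=t_*}<2\delta=\sigma_0(k-\sigma_0).
$$

By (4.1), $z-\sigma_0y$ cannot reach zero from below. Also $W>0$ on the interval, so the solution does not cease to exist. Thus $y\ge k^2/2$ for all $t\ge t_*$, and (2.6) is oscillatory. ∎

Now fix a bound state with $4<d\le5$, so that

$$
0<\delta\le1\le\varepsilon,\qquad 2<k\le3,\qquad \delta/k\le1/3.
$$

We compare $A$ with the powers $r^{-\sigma}$. Using (3.2), $r^2\beta=2y-z$ and $r^3\beta'=\delta z-\rho$, one finds

$$
\Big(\frac{\mu r^{-2\sigma}(r^\sigma A)'}{P^2}\Big)'=\frac{\mu r^{d-8-\sigma}}{P^3}\,B_\sigma A,
\qquad B_\sigma=\sigma(k-\sigma)\Pi+2\rho\big(\rho-\delta z-\sigma(2y-z)\big).
$$

Hence the pair of inequalities

$$
A>0,\qquad \dot A+\sigma A>0 \tag{4.2}
$$

propagates forward on any interval where $B_\sigma\ge0$. It is also preserved when $\sigma$ is increased. We use three values of $\sigma$:

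$$
B_0=2\rho(\rho-\delta z),\qquad B_\delta=2(\delta\Pi+\rho^2-2\delta\rho y),\qquad B_k=2\rho\big(\rho+2(z-ky)\big).
$$

The ratio $\rho/z$ tends to $d$ as $r\to0$ and to $0$ as $r\to\infty$. Let $t_0$ be the first time at which $\rho=\delta z$. Let $t_1$ be the unique zero of $N$, which exists because $N(0)=k$ and $N<0$ for large $r$. Then $B_0\ge0$ for $t\le t_0$, and $B_k\ge0$ for $t\ge t_1$.

**Claim.** *If $t_0<t_1$, then $B_\delta\ge0$ on $[t_0,t_1]$.*

The claim implies Proposition 4. By Lemma 3, (4.2) holds initially with $\sigma=0$. We propagate it using $\sigma=0,\delta,k$ in turn, omitting $\delta$ if $t_1\le t_0$. Thus $A>0$ everywhere, and $r^kA$ is eventually increasing.

*Proof of the claim.* Suppose $B_\delta(t_*)<0$ for some $t_*\in[t_0,t_1]$. At $t_*$ we have $0<z\le ky\le3y$. We verify the hypotheses of Lemma 5.

*Step 1: $u$ has a zero before $t_*$.* If $\rho\le\delta z$ at $t_*$, then $\rho\le z$. By (2.5), $\delta\le1$ and $y\ge z/3$,

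$$
\frac{B_\delta}{2\delta}\ge2y(z-\rho)-\frac{z^2}2+\rho^2\ge\Big(\rho-\frac z3\Big)^2+\frac{z^2}{18}>0 .
$$

Hence $\rho>\delta z$ at $t_*$.

There is no zero with $t\le t_0$. Before the first zero,

$$
\frac d{dt}(\rho-\delta z)+\delta(\rho-\delta z)=\dot\rho=2\rho\,\frac\alpha u,\qquad \Big(\frac\alpha u\Big)'=-\frac P{M'}<0 .
$$

At $t_0$ the left side of the first identity is nonpositive, so $\alpha/u\le0$ there. Thus $e^{\delta t}(\rho-\delta z)$ decreases from $t_0$ on, as long as $u>0$. Since it is zero at $t_0$ and positive at $t_*$, a zero of $u$ precedes $t_*$.

*Step 2: bounds at $t_*$.* The inequality $B_\delta<0$ gives $\delta\Pi<2\delta\rho y-\rho^2\le\delta^2y^2$. So $\Pi<\delta y^2$. With $s=z/y\in(0,3]$, this reads

$$
s(4-s)+\varepsilon J/y^2<2\delta .
$$

On $[\delta,3]$, concavity gives $s(4-s)\ge3\delta$. We conclude that at $t_*$

$$
z<\delta y,\qquad J/k<\tfrac23y^2 .
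$$

*Step 3: $y(t_*)\ge k^2/2$.* By (2.5), the function $G=y^2+J/k$ satisfies

$$
\dot G=\varepsilon G+(ky-z)^2/k\ge\varepsilon G .
$$

Since $\varepsilon/2\ge k/6$, Step 2 gives

$$
y(t)\le\sqrt{G(t)}\le\sqrt{5/3}\;y(t_*)\,e^{k(t-t_*)/6}\qquad(t\le t_*).
$$

Suppose $y(t_*)<k^2/2$. Because $\frac12\sqrt{5/3}<0.65<(9.7/12)^2$, we have

$$
y(t)<Y(t):=(9.7\,k/12)^2\,e^{k(t-t_*)/6}\qquad(t\le t_*).
$$

The first positive zero of the Bessel function $\mathsf J_6$ is $9.936\ldots$ [AS, Table 9.5]. So $\tilde v(t)=\mathsf J_6\big(9.7\,e^{k(t-t_*)/12}\big)$ is positive for $t\le t_*$. It solves $\ddot{\tilde v}+(Y-k^2/4)\tilde v=0$.

The Wronskian $\dot v\tilde v-v\dot{\tilde v}$ tends to $0$ at $-\infty$. Its derivative $(Y-y)v\tilde v$ is positive up to the first zero of $v$, which precedes $t_*$ by Step 1. At that zero the Wronskian equals $\dot v\tilde v<0$. This contradiction proves Step 3.

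By Steps 2 and 3, Lemma 5 applies and gives infinitely many zeros. This is impossible for a bound state. The claim and Proposition 4 follow. ∎

## 5. Proof of Theorem A

Assume (H) throughout this section.

**Lemma 6.** *For a bound state, $Q$ has a finite limit $Q_\infty<0$. Moreover, $\varphi/u\to+\infty$ at least exponentially fast, and $m\to+\infty$.*

*Proof.* Take $r_0\ge1$ beyond the last zero, so large that (2.7) holds for $r\ge r_0$. Put $F=\mu u\varphi$. Then

$$
F'=\frac{M''}{M'}F-Q,\qquad m'=2F,\qquad \psi'=-\frac m\mu,\qquad Q'=M'\psi .
$$

Let $Q^*(r)=1+\max_{[r_0,r]}|Q|$. Since $M''/M'<0$ and $1/\mu\le r$, successive integrations give

$$
|F|\le CrQ^*,\qquad |m|\le Cr^2Q^*,\qquad |\psi|\le Cr^4Q^* .
$$

Hence $Q^*(r)\le C+C\int_{r_0}^r s^4M'Q^*\,ds$. As $M'$ decays exponentially, Gronwall's lemma shows that $Q^*$ is bounded. So $Q$ converges exponentially fast to a limit $Q_\infty$, and

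$$
A=Q_\infty\beta+O(e^{-cr}).
$$

Since $\beta<0$ for large $r$, Proposition 4 forces $Q_\infty<0$.

The claim about $\varphi/u$ follows from $(\varphi/u)'=-Q/M'$. In particular $F>0$ for large $r$. By (2.7),

$$
(rF)'\ge r\big(\tfrac12|Q_\infty|-C\,rF\big)
$$

for large $r$. Thus $\liminf rF>0$, and $m'=2F$ gives $m\to+\infty$. ∎

**Lemma 7.** *Suppose $a$ gives a bound state with $n$ zeros. For small $\tau\ne0$, the value $a+\tau$ gives a divergent solution. It has $n$ zeros if $\tau>0$, and $n+1$ zeros if $\tau<0$.*

*Proof.* By Lemma 6, $\psi$ is eventually decreasing. Also $\beta\le2W\le-c$ for large $r$. Fix $b>0$ such that $\psi+b\beta<0$ for large $r$.

Let $(u_\tau,W_\tau)$ be the solution with parameter $a+\tau$, rescaled by (1.3) with $\lambda=1+b\tau$. Rescaling changes neither the type of a solution nor its number of zeros. The $\tau$-derivative at $\tau=0$ is $(\hat\varphi,\hat\psi)=(\varphi+b\alpha,\psi+b\beta)$.

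We have $\alpha/u=O(r^2)$, $P\to0$ and $\mu\beta'=O(1)$. So by Lemma 6 we can choose $R$ beyond the last zero such that $W(R)<0$ and, at $R$,

$$
\frac{\hat\varphi}u>0,\qquad \Big(\frac{\hat\varphi}u\Big)'=-\frac{Q+bP}{M'}>0,\qquad \hat\psi<0,\qquad \hat\psi'<0 .
$$

For small $\tau\neq0$, the function $u_\tau$ has exactly $n$ zeros in $(0,R]$, and $W_\tau(R)<0$. For $r\ge R$ put $g=u_\tau/u$ and $\Theta=W-W_\tau$. Then

$$
(M'g')'=M'\Theta g,\qquad (\mu\Theta')'=M'(g^2-1).
$$

At $R$ we have $g>0$, and the four numbers $g-1,\ g',\ \Theta,\ \Theta'$ all have the sign of $\tau$. By the equations, these signs persist and $|M'g'|$ increases, as long as $g>0$.

If $\tau>0$, then $g>1$, so there is no further zero. The Wronskian $M'g'=\mu(u_\tau'u-u_\tau u')$ stays away from zero, so $u_\tau$ is not a bound state. By Lemma 1 it is divergent.

If $\tau<0$, then while $0<g<1$ the solution continues to exist and $g'\le-c/M'$. Hence $g$ reaches zero. Just after this zero, $W_\tau<0$ and $w_\tau w_\tau'>0$. So the solution is divergent and has exactly $n+1$ zeros. ∎

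*Proof of Theorem A.* Let $Z(a)\in\{0,1,\dots,\infty\}$ be the number of zeros. Zeros are simple, so $Z$ is lower semicontinuous. By Lemma 1, $\mathcal S=\{Z<\infty\}$ is the set of $a$ for which $W$ becomes negative. Hence $\mathcal S$ is open.

Divergence is an open condition, and $Z$ is locally constant near a divergent solution. Together with Lemma 7, this shows that $Z$ is nonincreasing and right-continuous on each component of $\mathcal S$. Its jumps occur exactly at the bound states, and each has size one.

For large $a$ we have $Z(a)=0$. Indeed, (1.3) with $\lambda=a^{-1/(2+\ell)}$ turns the data into $w(0)=1$, $W(0)=\lambda^2$. The limiting solution with $W(0)=0$ has $W<0$ and $w,w'>0$ for $r>0$. Nearby solutions are therefore divergent and have no zeros.

As $a\to0$, the function $w/a$ converges locally uniformly to the regular solution of $w''+\frac{D-1}rw'+w=0$. That solution has infinitely many simple zeros, so $Z(a)\to\infty$.

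No component of $\mathcal S$ has a finite right endpoint. At such an endpoint $Z=\infty$, and lower semicontinuity would contradict monotonicity. Hence $\mathcal S=(a_\infty,\infty)$ for some $a_\infty\ge0$. Moreover $Z(a)\to\infty$ as $a\downarrow a_\infty$, by semicontinuity if $a_\infty>0$ and by the previous paragraph if $a_\infty=0$.

Thus $Z$ descends from $\infty$ to $0$ in steps of one. It equals $n$ on an interval $[a_n,a_{n-1})$, and the bound states are exactly the points $a_n$. ∎

## 6. Proof of Theorem B

**Classification.** A nonzero radial $H^1$ solution $U$ of (1.4) is of class $C^2$ and tends to zero at infinity, by standard regularity theory [MV, Proposition 4.1]. With $W=I_2*U^2-1$, it solves (1.1) for $\ell=0$, and $W\to-1$.

We have $U(0)\ne0$ by ODE uniqueness. Also $W(0)>0$, since otherwise $|U|$ would increase. After a sign change and a scaling, (1.2) holds. Cases (O) and (D) of Lemma 1 are excluded, so the solution is a bound state.

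Conversely, for a bound state, $W$ has a finite limit $W_\infty<0$ and $W-W_\infty=I_2*u^2$. Exactly one scaling makes $W_\infty=-1$. The classification now follows from Theorem A.

By scaling, we may work with the bound state $(u,W)$ with $n$ zeros and the radial operators

$$
H=-\Delta-W,\qquad L\xi=H\xi-2u\,I_2*(u\xi).
$$

Inner products are taken in $L^2(\mu\,dr)$.

**Kernel.** Let $L\xi=0$ and $\chi=2I_2*(u\xi)$. By elliptic regularity, $(\xi,\chi)$ is a regular solution of (2.1), so it is determined by its value at the origin. There $(\varphi,\psi)=(1,0)$ and $(\alpha,\beta)=(2a,2)$. Hence

$$
(\xi,\chi)=c_1(\varphi,\psi)+c_2(\alpha,\beta).
$$

The function $\mu(u'\xi-u\xi')=c_1Q+c_2P$ is integrable. Since $Q_\infty\ne0$, we get $c_1=0$. Since $\chi\in L^{2d/(d-2)}(\mathbb R^d)$ while $\beta\to2W_\infty\ne0$, we get $c_2=0$.

**The index is at least $n+1$.** The essential spectrum of $H$ starts at $-W_\infty>0$. By Sturm's oscillation theorem, $H$ has exactly $n$ negative eigenvalues, and its kernel is spanned by $u$. On the span of these $n+1$ eigenfunctions, $H\le0$. The nonlocal term of $L$ is strictly negative, so $L$ is negative definite there.

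**The index is at most $n+1$.** Let

$$
\mathcal X=\{\chi\in\dot H^1_{\rm rad}:\ \langle u^2,\chi\rangle=0\}.
$$

For $\chi\in\mathcal X$, the function $u\chi$ lies in $L^2$ and is orthogonal to $u$. Let $\xi_\chi\perp u$ solve $H\xi_\chi=u\chi$. We claim that

$$
\Phi(\chi):=\int_0^\infty\mu\big(\tfrac12\chi'^2-u\chi\,\xi_\chi\big)\,dr\ge0 . \tag{6.1}
$$

The form $\Phi$ is continuous on $\mathcal X$, and $C_c^\infty(0,\infty)\cap\mathcal X$ is dense in $\mathcal X$ because $d\ge3$. So we may assume $\chi\in C_c^\infty(0,\infty)$. Write $\xi=\xi_\chi$ and set

$$
h=\mu(u'\xi-u\xi')=\int_0^rM'\chi,\qquad \kappa=\frac hP,\qquad g=\chi-\kappa\beta,\qquad S=\mu(\alpha\xi'-\alpha'\xi).
$$

The functions $h,\kappa,g$ have compact support in $(0,\infty)$. Direct computation gives

$$
\kappa'=\frac{M'g}{P},\qquad S'=\mu u(\beta\xi-\alpha\chi),\qquad uS=P\xi-h\alpha .
$$

Therefore

$$
(\kappa S)'=\mu u\xi\chi-\mu u\alpha\,(2\kappa\chi-\kappa^2\beta).
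$$

Integrate this identity, use $2\mu u\alpha=-(\mu\beta')'$, and integrate by parts:

$$
2\int\mu u\xi\chi=\int\mu\beta'\,\big(2\kappa'g+2\kappa\chi'-\kappa^2\beta'\big).
$$

The function $T=Pg=P\chi-h\beta$ satisfies $T'=P(\chi'-\kappa\beta')$. Hence

$$
2\Phi(\chi)=\int\Big(\frac{\mu T'^2}{P^2}-\frac{2M'\mu\beta'}{P^3}T^2\Big)
=\int\frac{\mu A^2}{P^2}\Big[\Big(\frac TA\Big)'\Big]^2\ge0 .
$$

The last equality is Jacobi's factorization. It uses (3.2) and the positivity of $A$ from Proposition 4. This proves (6.1).

Now let $\eta\in H^1_{\rm rad}$ and $\chi=2I_2*(u\eta)$, so that $\int\mu\chi'^2=2\langle u\eta,\chi\rangle$. Impose the single linear condition $\chi\in\mathcal X$. Then

$$
\langle L\eta,\eta\rangle=\langle H\eta,\eta\rangle-2\langle u\chi,\eta\rangle+\tfrac12\int\mu\chi'^2
=\langle H(\eta-\xi_\chi),\eta-\xi_\chi\rangle+\Phi(\chi).
$$

This is nonnegative if $\eta-\xi_\chi$ is orthogonal to the $n$ negative eigenfunctions of $H$. So $L\ge0$ on a subspace of codimension at most $n+1$. ∎

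## 7. Proof of Theorem C

Here $k\ge4$, $\delta\ge2$ and $\varepsilon\le0$. By (2.5), $\Pi\le2yz-z^2/2$. In particular,

$$
z<\tfrac43y\quad\Longrightarrow\quad\Pi<\tfrac{16}9y^2<\delta y^2 . \tag{7.1}
$$

Let $0<a<1$. By Lemma 5, it suffices to find a point where $z<\frac43y$ and $y\ge k^2/2$.

The function $p=W-u$ satisfies $\Delta p=up$ and $p(0)=1-a>0$. While $u>0$, we therefore have $p'>0$ and $W\ge1-a$. By Sturm comparison, $u$ has a first zero $r_1$.

At $r_1$ we have $W_1:=W(r_1)>0$ and $|u'|>|W'|$. The latter inequality says $\Pi>z^2$. Combined with $\Pi\le2yz-z^2/2$ and (7.1), it gives

$$
z<\tfrac43y,\qquad r_1|W'|<r_1|u'|<\tfrac43W_1\qquad\text{at } r_1 .
$$

If $y\ge k^2/2$ at $r_1$, we are done. Otherwise let $[r_1,r_2)$ be the maximal interval on which $z<\frac43y$ and $y<k^2/2$. There $W>0$ and $\dot y>\frac23y$. So $r_2<\infty$, and the solution extends to $r_2$.

We claim that $|u|\le K:=4W_1/(3k)$ on $[r_1,r_2]$. Up to the first critical point of $u$ after $r_1$, the function $\mu|u'|$ decreases, so $|u|\le r_1|u'(r_1)|/k<K$. After that point the bound persists, because Sonin's function is nonincreasing:

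$$
\Big(u^2+\frac{u'^2}{W}\Big)'=-\frac{u'^2}{rW}\Big(2(d-1)-\frac zy\Big)\le0 .
$$

Integrating $\Delta W\ge-K^2$ and using $r^2\le k^2/(2W)$, we obtain on $[r_1,r_2]$

$$
W\ge W_1-\frac{r_1|W'(r_1)|}{k}-\frac{K^2r^2}{2d}\ge\frac23W_1-\frac{2W_1^2}{27\,W}.
$$

At a point where $W=W_1/2$, the right side would equal $\frac{14}{27}W_1>W$. So $W>W_1/2$ throughout, and

$$
\frac\rho y=\frac{y\,u^2}{W^2}<\frac{32}9\le\frac43\Big(k-\frac43\Big).
$$

By (4.1), $z-\frac43y$ cannot reach zero at $r_2$. Hence $y=k^2/2$ and $z<\frac43y$ at $r_2$, and Lemma 5 gives infinitely many zeros.

For $a\ge1$ we use two results of [CSV]. By their Theorem 1.1, $a=1$ gives the unique positive solution tending to zero. By their Lemma 3.1, a solution with $a>1$ stays above this one for as long as it exists. It is therefore positive, and by uniqueness it is not a bound state. ∎
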